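\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\cond}{\operatorname{cond}}
\title[Divisor functions, sieve weights and primes]{Divisor functions, sieve weights and the level of distribution of the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that if the divisor functions $\tau_k$, with each variable confined to a progression, have exponent of distribution $1$ with some power saving, then the Elliott--Halberstam conjecture holds in every fixed residue class. The same conclusion follows from the conjecture of Bettin--Chandee--Radziwi\l\l\ on Kloosterman fractions. Both implications come from an unconditional reduction of Type II sums to Type I sums, valid at every level. Assuming GRH as well, we deduce lower bounds of the full conjectured size for Montgomery's form factor as $\alpha\downarrow1$, and for the variance of the primes in intervals of length $X^{o(1)}$.
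\end{abstract}
\maketitle

\section{Introduction}
Write $c_q$ for the Ramanujan sum. The Selberg weight of level $z\ge1$ is
\begin{equation}\label{lambda}
\lambda_z(n):=\sum_{q\le z}\frac{\mu(q)}{\varphi(q)}c_q(n)=\sum_{d\mid n}\rho_{z,d},\qquad
\rho_{z,d}:=\frac{d\mu(d)}{\varphi(d)}\sum_{\substack{t\le z/d\\(t,d)=1}}\frac{\mu^2(t)}{\varphi(t)}.
\end{equation}
Comparing $\Lambda$ with $\lambda_z$ gives lower bounds for the pair correlation of the zeros of $\zeta(s)$, and for the variance of the primes \cite{GGOS00,GY01}. The strength of these bounds depends on the largest $z$ for which one can evaluate
\begin{equation}\label{twosums}
\sum_{n\le X}\lambda_z(n)\lambda_z(n+a)\qquad\text{and}\qquad\sum_{n\le X}\Lambda(n)\lambda_z(n+a).
\end{equation}
The classical range is $z\le X^{1/2-\eps}$, and to reach the conjectured constants one needs $z=X^{1-\eps}$. Walker \cite{Wa21} took the first sum to $z=X^{27/53-\eps}$, using a bound of Bettin--Chandee \cite{BC18} that has since been improved (see Pascadi \cite{Pa26}). For the second sum he had to assume a conjecture on primes in progressions. Indeed, that sum calls for an estimate such as
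\begin{equation}\label{EH}
\sum_{\substack{q\le Q\\(q,a)=1}}\Big|\psi(X;q,a)-\frac{X}{\varphi(q)}\Big|\ll_A\frac{X}{(\log X)^A}\qquad\text{for all }A>0.
\end{equation}
With $Q=X^{1-\eps}$ this is the Elliott--Halberstam conjecture for the fixed class $a$. To our knowledge it remains open for $Q=X^{1/2+\eps}$.

Our main result is that \eqref{EH}, in the full range, follows from either of two conjectures that make no mention of primes. By a \emph{progression of difference $s$} we mean the integers of a bounded interval that lie in one class modulo $s$. For a finitely supported sequence $f$ and $(a,q)=1$, put
\[
\Delta(f;q,a):=\sum_{n\equiv a\,(q)}f(n)-\frac1{\varphi(q)}\sum_{(n,q)=1}f(n).
\]
The first conjecture is the familiar one that each $\tau_k$ has exponent of distribution $1$, in a form which lets us localise the variables. It is a statement about unweighted lattice points.

\begin{Conjecture}[Divisor functions in progressions]\label{DIV}
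For all $k\ge1$ and $\eps>0$ there is a $\delta>0$ with the following property. If $X=N_1\cdots N_k$ and $P_j\subset[1,N_j]$ are progressions of difference $s\le X^\delta$, then
\[
\sum_{\substack{q\le X^{1-\eps}\\(q,s)=1}}\max_{(a,q)=1}|\Delta(1_{P_1}*\cdots*1_{P_k};q,a)|\ll_{k,\eps}X^{1-\delta}.
\]
\end{Conjecture}
\noindent Nothing is required of the size of $\delta$. The second conjecture is the case of bounded coefficients in \cite[Conjecture 1]{BCR17}, which was put forward as a route to the Lindel\"of Hypothesis. We write $e(t)=e^{2\pi it}$.

\begin{Conjecture}[Bettin--Chandee--Radziwi\l\l]\label{KF}
Let $\nu,\alpha,\beta$ be $1$-bounded and supported on $[H,2H)$, $[M,2M)$, $[N,2N)$ respectively, with $H\le(MN)^{1/2}$. Then
\[
\sum_h\sum_{(m,n)=1}\nu(h)\alpha(m)\beta(n)e\Big(\frac{h\overline m}{n}\Big)\ll_\eps(MN)^\eps\Big((HMN)^{\frac12}(M+N)^{\frac12}+H(M+N)\Big).
\]
\end{Conjecture}

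\begin{Theorem}\label{main}
Assume either Conjecture \ref{DIV} or Conjecture \ref{KF}. Then \eqref{EH} holds with $Q=X^{1-\eps}$, for every $\eps>0$ and every fixed $a\ne0$.
\end{Theorem}

Combinatorial identities split $\Lambda$ into pieces of divisor functions and Type II sums, so a link between $\tau_k$ and \eqref{EH} is not new. It was exploited just beyond $X^{1/2}$ by Fouvry \cite{Fo85}, and it underlies \cite{BFI86,Ma25}. The difficulty is that the known Type II estimates run out as $Q$ grows. Consider the terms in which every variable is short, which is essentially the problem of smooth numbers in progressions. These have been handled only up to $Q=X^{5/8-\eps}$, by Pascadi \cite{Pa25}, and Conjecture \ref{DIV} says nothing about them directly. We show that they need no separate input, at any level, once the following Type I estimate is available.

\begin{Definition}[Type I hypothesis, $I(\theta)$]\label{defI}
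Let $\frac12<\theta\le1$. We say that $I(\theta)$ holds if for all $k\ge1$ and $\eps>0$ there is a $\delta>0$ with the following property. Let $X=UN_1\cdots N_k$ with $N_1\ge X^\eps$. Let $\gamma$ be $1$-bounded and supported on $[1,U]$, and let $P_j\subset[1,N_j]$ be a progression of difference $s_j\le X^\delta$. If $Q\le X^{-\eps}\min(X^\theta,X/U)$ and $1\le|a|\le X^\delta$, then
\[
\sum_{\substack{q\le Q\\(q,as_1)=1}}|\Delta(\gamma*1_{P_1}*\cdots*1_{P_k};q,a)|\ll_{k,\eps}X^{1-\delta}.
\]
\end{Definition}
\noindent Here the unweighted variables are, in total, longer than the modulus, so no cancellation is asked of $\gamma$. Theorem \ref{main} is the combination of the next two results.

\begin{Proposition}\label{toI}
Each of Conjectures \ref{DIV} and \ref{KF} implies $I(1)$.
\end{Proposition}

\begin{Theorem}\label{reduction}
Assume $I(\theta)$. For every $\eps>0$ there is a $\delta>0$ such that \eqref{EH} holds with $Q=X^{\theta-\eps}$, uniformly for $1\le|a|\le X^\delta$. On the Generalised Riemann Hypothesis (GRH), the right-hand side may be replaced by $X^{1-\delta}$.
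\end{Theorem}

The idea is as follows. Write $mn\equiv a\pmod q$ as $mn-qr=a$, and note that $r$ is an unweighted variable of size $X/Q$. Suppose that $n$ is slightly shorter than $r$. The Cauchy--Schwarz inequality in $(n,q)$ produces two solutions $(m,r)$ and $(m',r')$ with $m-m'=jq$ for some small $j$, and then
\begin{equation}\label{idea}
mr'-m'r=-aj.
\end{equation}
If we regard $m'$ as the modulus, this is the problem we began with, except that $n$ has been replaced by the unweighted variable $r'$. The factorisation of $m$ is intact. So we may repeat the step, until so few weighted variables remain that $I(\theta)$ applies.

A single dispersion step of this kind goes back to Fouvry \cite{Fo82}. It is used by Fouvry--Radziwi\l\l\ \cite{FR18} and by Maynard \cite{Ma25}, in each case followed by bounds for exponential sums. In a related spirit, Tao \cite[Section 5]{Ta15} sketched how the distribution of pieces of $\tau_k$ bears on the least quadratic non-residue. We believe that the iteration, and its consequences for the primes, are new. The device of removing the characters of small conductor is borrowed from Drappeau \cite{Dr17}.\\

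We now return to \eqref{twosums}. Let
\begin{equation}\label{sing}
\mathfrak S_z(a):=\sum_{q\le z}\frac{\mu^2(q)}{\varphi(q)^2}c_q(a)=\mathfrak S(a)+O\Big(\frac{|a|}{z}\Big)\qquad(a\ne0),
\end{equation}
where $\mathfrak S(a)$ is the singular series for prime pairs.

\begin{Proposition}\label{corr}
Assume $I(\theta)$. For every $\eps>0$ there is a $\delta>0$ such that, for $1\le w,z\le X^{\theta-\eps}$, $Y\le X$ and $1\le|a|\le X^\delta$,
\[
\sum_{n\le Y}\lambda_z(n)\lambda_w(n+a)=\mathfrak S_{\min(z,w)}(a)Y+O(X^{1-\delta}).
\]
On GRH we also have $\sum_{n\le Y}\Lambda(n)\lambda_z(n+a)=\mathfrak S_z(a)Y+O(X^{1-\delta})$.
\end{Proposition}

Our first application concerns Montgomery's form factor
\[
F_T(\alpha):=\frac{2\pi}{T\log T}\sum_{0<\gamma,\gamma'\le T}T^{i\alpha(\gamma-\gamma')}\frac{4}{4+(\gamma-\gamma')^2},
\]
the sum being over ordinates of zeros of $\zeta(s)$. Montgomery \cite{Mo73} conjectured that $F_T(\alpha)\to1$ for $\alpha\ge1$. On GRH, Goldston--Gonek--\"Ozl\"uk--Snyder \cite{GGOS00} proved the lower bound $\frac32-\alpha-o(1)$. Walker \cite{Wa21} obtained $\frac{127-100\alpha}{53}-o(1)$ for $1\le\alpha<\frac{95}{94}$, assuming square-root cancellation for primes in progressions to moduli up to $X^{27/53}$. As $\alpha\downarrow1$ these bounds tend to $\frac12$ and $\frac{27}{53}$.

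\begin{Theorem}[Lower bound on $F_T(\alpha)$]\label{formfactor}
Assume GRH and $I(\theta)$. For every $\eps>0$ there is a $\delta>0$ such that $F_T(\alpha)\ge\theta-\eps$ whenever $1\le\alpha\le1+\delta$ and $T\ge T_0(\eps)$.
\end{Theorem}

Our second application concerns the variance of the primes in intervals of length $h$, which is conjectured to be asymptotic to $hX\log(X/h)$ (see \cite{GM87}). For $h=X^{o(1)}$, the lower bounds of \cite{GY01} and \cite{Wa21} again capture the proportions $\frac12$ and $\frac{27}{53}$.

\begin{Theorem}\label{variance}
Assume GRH and $I(\theta)$. For every $\eps>0$ there is a $\delta>0$ such that, for $1\le h\le X^\delta$ and $X\ge X_0(\eps)$,
\[
\int_X^{2X}(\psi(x+h)-\psi(x)-h)^2\,dx\ge(\theta-\eps)hX\log X.
\]
\end{Theorem}
\noindent On either conjecture we may take $\theta=1$ in both theorems. We emphasise that we do not prove $I(\theta)$ for any $\theta>\frac12$: the reduction is unconditional, but its arithmetic consequences are not.\\

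\noindent\textbf{Notation.} We write $A\lessapprox B$ if $A\ll_\xi X^\xi B$ for every $\xi>0$. Implied constants may depend on all fixed exponents and on the number of factors in a convolution. We always take $X$ large and $\eps<\frac12$. A sequence has \emph{length} $N\ge1$ if it is supported on $[1,N]$; we do not ask that $N$ be minimal. We freely use the divisor bound, and the fact that for $1\le s\le X^{O(1)}$ there are $\lessapprox1$ integers $q_0\le X^{O(1)}$ with $q_0\mid s^\infty$. With $f(\chi):=\sum_nf(n)\chi(n)$, we set
\begin{align*}
\Delta_R(f;q,a)&:=\frac1{\varphi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi>R}}\overline\chi(a)f(\chi),\\
E(\alpha,P;q,b)&:=\sum_{(m,q)=1}\alpha(m)\sum_{r\in P}\Big(1_{mr\equiv b\,(q)}-\frac1q\Big).
\end{align*}
Thus $\Delta_1=\Delta$. At most $R^2$ characters modulo $q$ have conductor at most $R$.

\section{Proof of Proposition \ref{toI}}
When a long progression is present, the choice of $R$ hardly matters.

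\begin{Lemma}\label{plain}
Let $P$ be a progression of difference $s$, and let $(q,bs)=1$. If $\chi$ is a character modulo $q$ of conductor $d$, then
\begin{equation}\label{charsum}
\sum_{r\in P}\chi(r)=1_{d=1}\frac{\varphi(q)}q|P|+O(d\tau(q)).
\end{equation}
Consequently, for $R\ge1$,
\begin{equation}\label{DeltaE}
\Delta_R(\alpha*1_P;q,b)=E(\alpha,P;q,b)+O\Big(\frac{R^3\tau(q)}{\varphi(q)}\|\alpha\|_1\Big).
\end{equation}
\end{Lemma}
\begin{proof}
Let $\chi^*$ be the primitive character inducing $\chi$. The sum in \eqref{charsum} equals
\[
\sum_{\substack{v\mid q\\(v,d)=1}}\mu(v)\sum_{\substack{r\in P\\v\mid r}}\chi^*(r).
\]
The inner sum runs over a progression whose difference $vs$ is coprime to $d$. It is therefore $O(d)$ if $d>1$, and $|P|/v+O(1)$ if $d=1$. Applying \eqref{charsum} to each character of conductor at most $R$ gives \eqref{DeltaE}.
\end{proof}

Take data as in Definition \ref{defI} with $\theta=1$. Put $L=X^\delta$, where $\delta$ is small in terms of $k$ and $\eps$. It suffices to obtain a bound $\lessapprox X/L$, since we may then halve $\delta$.

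\begin{proof}[Proof of $I(1)$ assuming Conjecture \ref{DIV}]
Let $g=1_{P_1}*\cdots*1_{P_k}$ and $V=X/U$. Then $V\ge X^\eps$ and $Q\le V^{1-\eps}$. Summing trivially over the support of $\gamma$, we need only show that
\[
\sum_{\substack{q\le Q\\(q,s_1)=1}}\max_{(b,q)=1}|\Delta(g;q,b)|\lessapprox V/L.
\]
Write $q=q_0q'$, where $q_0\mid(s_2\cdots s_k)^\infty$ and $(q',s_1\cdots s_k)=1$. The trivial bound $\Delta(g;q,b)\lessapprox V/q$ disposes of the terms with $q_0>L$.

For $q_0\le L$, split each $P_j$ into progressions of difference $s=q_0s_1\cdots s_k\le L^{k+1}$. On each of the resulting pieces of $g$, the product of the variables is constant modulo $q_0$. Conjecture \ref{DIV}, applied to the moduli $q'$, therefore lets us replace $\sum_{n\equiv b\,(q)}g(n)$ by
\[
\frac1{\varphi(q')}\sum_{\substack{n\equiv b\,(q_0)\\(n,q')=1}}g(n)=\frac1{\varphi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi\mid q_0}}\overline\chi(b)g(\chi).
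\]
The total cost is $O(L^{1+k(k+1)}V^{1-\delta_0})$, for some $\delta_0=\delta_0(k,\eps)>0$. By \eqref{charsum} for $P_1$, the non-principal characters contribute $\lessapprox L^2V/N_1$ in total. Both errors are acceptable for small $\delta$.
\end{proof}

\begin{proof}[Proof of $I(1)$ assuming Conjecture \ref{KF}]
Write the convolution as $\alpha*1_P$, where $P=P_1$ consists of the $r\equiv c\pmod s$ in an interval $I\subset[1,N_1]$. Then $\alpha\lessapprox1$ has length $M=X/N_1$, and $M,Q\le X^{1-\eps}$. By \eqref{DeltaE} it suffices to bound $\sum_q\beta(q)E(\alpha,P;q,a)$, where $\beta$ is $1$-bounded and supported on the $q\le Q$ coprime to $as$.

By the divisor bound, any set $\mathcal B$ of pairs $(m,r)$ contributes $\lessapprox|\mathcal B|+Q$. So we may discard the $m\le M/L$. We may also replace $1_I$ by a smooth function $\phi$ supported on $I$, with $\phi^{(j)}\ll_j(L/N_1)^j$. Poisson summation gives
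\[
\sum_{\substack{r\equiv c\,(s)\\mr\equiv a\,(q)}}\phi(r)=\sum_{h\in\mathbb Z}e\Big(\frac{hc\overline q}{s}+\frac{ah\overline{sm}}{q}\Big)\int\phi(squ)e(-hu)\,du.
\]
The term $h=0$ cancels the subtracted mean, up to a total error $\lessapprox X/L$.

Restrict to dyadic ranges $m\asymp M_1$ and $q\asymp Q_1$, and fix $q$ modulo $s$. The terms with $|h|>L^2sQ_1/N_1$ are negligible, and the integral is supported on $u\ll N_1/Q_1$. For each $u$ we have a trilinear form in $ah$, $sm$ and $q$, with $0<|ah|\le L^4Q_1/N_1$. This last quantity is $o((M_1Q_1)^{1/2})$, since $M_1N_1^2\gg X^{1+\eps}/L$. Conjecture \ref{KF} applies (after conjugation when $ah<0$), and bounds the contribution by
\[
L^{O(1)}\Big((M_1N_1)^{1/2}(M_1+Q_1)^{1/2}+M_1+Q_1\Big)\ll L^{O(1)}X^{1-\eps/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{reduction}}
We first record two consequences of the large sieve.

\begin{Lemma}\label{LS}
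Let $1\le Q,M\le X$ and $R\ge1$. If $\alpha\lessapprox1$ has length $M$, then
\begin{equation}\label{BDH}
\sum_{q\le Q}\frac1{\varphi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi>R}}|\alpha(\chi)|^2\lessapprox\Big(Q+\frac MR\Big)M.
\end{equation}
If $g\lessapprox1$ has length $X$, and $R\le X^{1/2}$ and $1\le|a|\le X$, then
\begin{equation}\label{trivial}
\sum_{\substack{q\le Q\\(q,a)=1}}|\Delta_R(g;q,a)|\lessapprox(X\|g\|_1)^{1/2}+Q.
\end{equation}
\end{Lemma}
\begin{proof}
Write $q=dv$ with $d=\cond\chi$, so that $\alpha(\chi)=\alpha_v(\chi^*)$, where $\alpha_v(m)=\alpha(m)1_{(m,v)=1}$. The large sieve \cite[Chapter 27]{Da00} gives
\[
\sum_{d\le D}\ \sum_{\chi^*\,(d)\text{ primitive}}|\alpha_v(\chi^*)|^2\ll(D^2+M)\|\alpha\|_2^2.
\]
Summing over $v$ and over dyadic ranges of $d$ yields \eqref{BDH}. Combined with the Cauchy--Schwarz inequality, the same argument shows that the characters of conductor at most $R$ contribute $\lessapprox X^{1/2}\|g\|_2$ to \eqref{trivial}. Finally, $\sum_{q\le Q}\sum_{n\equiv a\,(q)}|g(n)|\lessapprox\|g\|_1+Q$.
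\end{proof}

The next lemma makes \eqref{idea} precise. It is unconditional.

\begin{Lemma}[Exchange lemma]\label{exchange}
Let $\alpha,\beta\lessapprox1$ have lengths $M,N$. For $Q\ge1$ put
\[
X=MN,\qquad K=X/Q,\qquad J=M/Q=K/N.
\]
Suppose that $2\le J\le N^{1/7}$ and $1\le R,|a|\le J$. Define
\[
\mathcal E:=\sum_{q\le M}\max|E(\alpha1_{P'},P;q,b)|,
\]
the maximum being over progressions $P\subset[1,K]$ and $P'\subset[1,M]$ of differences $s,s'\le J^3$, and integers $1\le|b|\le J^3$, subject to $(q,bs)=1$. Then
\[
\Big(\sum_{\substack{Q<q\le2Q\\(q,a)=1}}|\Delta_R(\alpha*\beta;q,a)|\Big)^2\lessapprox\frac{X^2}R+XJ^3\mathcal E.
\]
\end{Lemma}
\begin{proof}
Throughout, $q$ runs over $(Q,2Q]$ with $(q,a)=1$. Put $\nu=N/Q$. For $(b,q)=1$ let
\[
w_q(b):=\#\{1\le n\le\nu q:\ bn\equiv a\ (q)\},\qquad u_q(b):=w_q(b)-\nu.
\]
We have $\Delta_R(\alpha*\beta;q,a)=\sum_{(n,q)=1}\beta(n)\Delta_R(\alpha;q,a\overline n)$. By the Cauchy--Schwarz inequality, the square to be estimated is $\lessapprox QN\cdot V$, where
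\[
V:=\sum_q\sum_{\substack{b\,(q)\\(b,q)=1}}w_q(b)|\Delta_R(\alpha;q,b)|^2.
\]
As $QN=X/J$, it suffices to prove that
\begin{equation}\label{Vgoal}
V\lessapprox XJ/R+J^4\mathcal E.
\end{equation}
In particular, errors $\lessapprox X$ are acceptable.

Write $\Delta_R(\alpha;q,b)=A_q(b)-B_q(b)$, where
\[
A_q(b)=\sum_{m\equiv b\,(q)}\alpha(m),\qquad B_q(b)=\frac1{\varphi(q)}\sum_{\cond\chi\le R}\overline\chi(b)\alpha(\chi).
\]
Then $V=V_0+V_1-2\Re V_2+V_3$, where $V_0,V_1,V_2,V_3$ are the sums over $q$ and $b$ of
\[
\nu|A_q-B_q|^2,\qquad u_q|A_q|^2,\qquad u_qA_q\overline{B_q},\qquad u_q|B_q|^2
\]
respectively.

By orthogonality and \eqref{BDH}, $V_0\lessapprox\nu(Q+M/R)M=X+XJ/R$.

For any character $\chi$ modulo $q$ of conductor at most $R^2$, including the principal one, \eqref{charsum} gives $\sum_bu_q(b)\chi(b)\lessapprox R^2$. Hence $V_3\lessapprox R^6M^2/Q\le MJ^7\le X$.

Next,
\[
V_2=\sum_q\frac1{\varphi(q)}\sum_{\cond\chi\le R}\overline{\alpha(\chi)}\sum_{(m,q)=1}\alpha(m)\chi(m)u_q(m).
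\]
Split $m$ into classes modulo $\cond\chi$, and let $P$ be the set of integers in $[1,\nu q]\subset[1,K]$. Since $|P|/q=\nu+O(1/q)$ and $q\le M$, we obtain
\[
V_2\lessapprox JR^2(R\mathcal E+M)\le J^4\mathcal E+X.
\]

It remains to treat
\[
V_1=\sum_q\sum_{\substack{m\equiv m'\,(q)\\(m',q)=1}}\alpha(m)\overline{\alpha(m')}u_q(m').
\]
For each $m'$, counting the divisors of $m'n-a$ shows that
\begin{equation}\label{usum}
\sum_{q:\,(q,m')=1}|u_q(m')|\lessapprox N+Q1_{m'\mid a}.
\end{equation}
So the terms $m=m'$ contribute $\lessapprox X$. By symmetry we may now suppose that $m=m'+jq$ with $1\le j\le J$. Given $j$, factor
\[
m'=q_0q',\qquad q_0\mid(aj)^\infty,\qquad(q',aj)=1.
\]
There are $\lessapprox M/J$ values of $m'$ with $q_0>J$. By \eqref{usum}, their contribution, summed over $j$, is $\lessapprox J(MN/J+Q)\ll X$. We assume from now on that $q_0\le J$.

We now switch to the complementary variable. On writing $m'n-a=qr$, we see that $w_q(m')$ counts the integers $r$ with
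\[
-a/q<r\le\nu m'-a/q,\qquad qr\equiv-a\pmod{m'}.
\]
Replace this range by $1\le r\le\nu m'$. This affects only the $O(J)$ integers $r$ within distance $J$ of $0$ or $\nu m'$. For given $m'$ and $r$, the congruence is soluble only if $(r,m')\mid a$, so it has at most $|a|(Q/m'+1)$ solutions $q$. The total error is thus $\lessapprox J^3M\le X$. We are left with
\begin{equation}\label{switched}
\sum_{j\le J}\sum_{\substack{m'\le M\\q_0\le J}}\Big|\sum_{\substack{Q<q\le2Q\\(q,am')=1}}\alpha(m'+jq)\Big(\#\{1\le r\le\nu m':qr\equiv-a\ (m')\}-\nu\Big)\Big|.
\end{equation}

Split $q$ into reduced classes modulo $|a|q_0$, of which there are at most $J^2$, and fix one class. Then $m=m'+jq$ runs through a progression $P'$ of difference $j|a|q_0\le J^3$, which we may intersect with $[1,M]$. The congruence modulo $q_0$ confines $r$ to a progression $P\subset[1,K]$ of difference $q_0$, with $|P|=\nu q'+O(1)$. Since $m\equiv jq\pmod{q'}$ and $(j,q')=1$, the remaining conditions on $q$ and $r$ are equivalent to
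\[
(m,q')=1,\qquad mr\equiv-aj\pmod{q'}.
\]
So this class contributes $E(\alpha1_{P'},P;q',-aj)$ to the inner sum in \eqref{switched}, with an error $\lessapprox M/q'$. Note that $(q',ajq_0)=1$. Summing over $j$, $q_0$, the classes and $q'$, we find that \eqref{switched} is $\lessapprox J^4(\mathcal E+M)$. This proves \eqref{Vgoal}.
\end{proof}

We now iterate. In the next statement $i$ bounds the number of exchanges. The essential point is that $\eta$ does not depend on $l$.

\begin{Proposition}\label{induction}
Assume $I(\theta)$. For all integers $i\ge1$ and $k\ge0$, and all $\eps>0$, there is an $\eta>0$ with the following property. Let
\[
f=\gamma_0*\gamma_1*\cdots*\gamma_l*1_{P_1}*\cdots*1_{P_k},
\]
where $\gamma_j\lessapprox1$ has length $U_j$, and $P_j\subset[1,N_j]$ is a progression of difference $s_j$. Put $U=U_0\cdots U_l$ and $X=UN_1\cdots N_k$. Let $1\le Q\le X^{\theta-\eps}$, and suppose that
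\begin{enumerate}
\item $U\le(X/Q)^{i/2}$ and $U_0\le(X/Q)^{1/2}$;
\item $U_1,\dots,U_l$, $s_1,\dots,s_k$, $|a|$ and $R$ all lie in $[1,X^\eta]$;
\item $N_1\ge X^\eps$, if $k\ge1$.
\end{enumerate}
Then, with $s_1:=1$ if $k=0$,
\[
\sum_{\substack{q\le Q\\(q,as_1)=1}}|\Delta_R(f;q,a)|\lessapprox XR^{-1/2}.
\]
\end{Proposition}
\begin{proof}
We use induction on $i$. If $i=1$, put $\kappa=\eps/40$. If $i\ge2$, let $\eta'\le\eps/4$ be admissible for the parameters $(i-1,k+1,\eps/2)$, and put
\[
l'=k+\lceil2/\eta'\rceil+1,\qquad\kappa=\frac{\eta'}{32l'+88}\le\frac\eps{40}.
\]
Let $\delta$ be the exponent supplied by $I(\theta)$ for the parameters $(\max(k,1),\kappa/2)$, and set $\eta=\min(\kappa,\delta)$.

Condition (1) persists when $Q$ is decreased, and the modulus $1$ contributes nothing. So it suffices to bound the sum $S$ over $Q<q\le2Q$, where $2\le2Q\le X^{\theta-\eps}$. Put $K=X/Q\ge X^\eps$.

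\emph{Case 1: $Q\le X^{\eps/4}$.} Suppose first that $k\ge1$. Since $\Delta_{2Q}(f;q,a)=0$, two applications of \eqref{DeltaE} give $S\lessapprox(R^3+Q^3)X/N_1\ll X^{1-\eps/4}$. If $k=0$, then $f$ is a convolution of two sequences whose lengths lie in $[X^{1/3},X^{2/3}]$. The Cauchy--Schwarz inequality and \eqref{BDH} then give $S\lessapprox X/R$.

\emph{Case 2: $U\le KX^{-\kappa}$.} Here $k\ge1$ and $2Q\le X^{-\kappa/2}X/U$. So $I(\theta)$ applies to a suitable multiple of $\gamma=\gamma_0*\cdots*\gamma_l$. Passing from $\Delta$ to $\Delta_R$ by \eqref{DeltaE}, we get $S\lessapprox X^{1-\delta}+R^3X^{1-\eps}$, which suffices. When $i=1$ we are always in this case.

\emph{Case 3: $Q>X^{\eps/4}$ and $U>KX^{-\kappa}$.} As $U_0\le KX^{-\kappa}$ and $\eta\le\kappa$, some initial product $N=U_0\cdots U_t$ lies in $[KX^{-2\kappa},KX^{-\kappa}]$. Put $\beta=\gamma_0*\cdots*\gamma_t$, and let $\alpha$ be the convolution of the other factors, of length $M=X/N$. Then
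\[
X^\kappa\le J=K/N\le X^{2\kappa},\qquad N\ge K^{1/2}\ge J^7.
\]
Lemma \ref{exchange} applies, and since $R\le J$ it is enough to show that
\begin{equation}\label{Egoal}
\mathcal E\lessapprox X/J^4.
\end{equation}

Group $\gamma_{t+1},\dots,\gamma_l$ greedily into convolutions of length at most $X^{\eta'}$, all but one having length at least $X^{\eta'/2}$. Then $\alpha$ has at most $l'$ factors. We regard $E(\alpha1_{P'},P;q,b)$ as a weighted sum over tuples $(n_1,n_2,\dots,r)$, where $m=n_1n_2\cdots$.

Fix $b,s,s'$, for which there are $O(J^9)$ choices, and put $L=\lceil J^5\rceil\ll\min(M,K)$. Divide the range of each $n_j$, and the range $[1,K]$ of $r$, into $L$ equal intervals. Fix also each $n_j$ modulo $s'$, and $r$ modulo $s$. This partitions the tuples into $O(J^{8l'+8})$ cells, independently of $q$, $P$ and $P'$. Let $E_{\mathcal C}(q)$ be the sum over the whole of a cell $\mathcal C$. Let $E^+_{\mathcal C}(q)$ be the same sum with the weights replaced by their absolute values, and let $\|\mathcal C\|$ be the total of those absolute values.

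If a cell lies only partly in the region $m\in P'$, $r\in P$, then its contribution has modulus at most $E^+_{\mathcal C}(q)+2\|\mathcal C\|/q$. Throughout such a cell, either $m$ is within $l'M/L$ of an end of the interval defining $P'$, or $r$ is within $K/L$ of an end of the interval defining $P$. These cells therefore satisfy $\sum\|\mathcal C\|\lessapprox MK/L\le X/J^4$. Hence
\begin{equation}\label{cells}
\mathcal E\lessapprox\frac X{J^4}+\sum_{b,s,s'}\sum_{\mathcal C}\sum_{\substack{q\le M\\(q,bs)=1}}\big(|E_{\mathcal C}(q)|+|E^+_{\mathcal C}(q)|\big).
\end{equation}

Each cell, with or without absolute values, defines a convolution with $k+1$ progressions. We list first the progression containing $r$, which has length $K$. The total length is $X'=MK=XJ$, and the moduli go up to $Q'=M$. We have
\[
Q'=QJ\le(X')^{\theta-\eps/2},\qquad X'/Q'=K\ge(X')^{\eps/2},\qquad U/N\le K^{(i-1)/2}.
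\]
The differences of the progressions, and $|b|$, are at most $X^\eta J^3\le X^{\eta'}$. So the inductive hypothesis applies, with trivial $\gamma_0$ and with $X^{\eta'}$ in place of $R$. Together with \eqref{DeltaE}, it shows that each sum over $q$ in \eqref{cells} is
\[
\lessapprox JX^{1-\eta'/2}+X^{3\eta'}M\ll JX^{1-\eta'/2}.
\]
Since $J^{8l'+22}\le X^{\eta'/2}$, we obtain \eqref{Egoal}.
\end{proof}

\begin{Proposition}\label{allconv}
Assume $I(\theta)$. For every $\eps>0$ there is an $\eta>0$ with the following property. Let $f=f_1*\cdots*f_l$, where $f_j$ is $1$-bounded of length $N_j$ and $N_1\cdots N_l\le X$. Suppose that $f_j$ is the indicator function of an interval whenever $N_j>X^\eta$. Then, for $1\le R,|a|\le X^\eta$,
\[
\sum_{\substack{q\le X^{\theta-\eps}\\(q,a)=1}}|\Delta_R(f;q,a)|\lessapprox XR^{-1/2}.
\]
\end{Proposition}
\begin{proof}
Put $Q=X^{\theta-\eps}$ and $i=\lceil2/\eps\rceil$, so that $X\le(X/Q)^{i/2}$. Let $\eta_0=\eps$. Choose $\eta_{v+1}<\eta_v$ to be admissible in Proposition \ref{induction} for the parameters $(i,k,\eta_v)$, for every $k\le1/\eta_v$. We take $\eta=\eta_i$.

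By appending factors supported at $1$, each assigned a length at most $X^\eta$, we may suppose that $N_1\cdots N_l=X$. For some $0\le v<i$, the lengths lying in $(X^{\eta_{v+1}},X^{\eta_v}]$ have product at most $X^{1/i}\le(X/Q)^{1/2}$. Let $\gamma_0$ be the convolution of the corresponding factors. There are at most $1/\eta_v$ longer factors, all of them intervals. The other factors have length at most $X^{\eta_{v+1}}$. So Proposition \ref{induction} applies.
\end{proof}

\begin{Lemma}\label{mobius}
Assume $I(\theta)$. For every $\eps>0$ there are $0<\delta\le\eta\le\eps/4$ with the following property. Let $u$ be a positive integer, let $I$ be an interval, let $y>0$ and $Y\le X$, and put
\[
f(n)=1_{n\le Y}\sum_{\substack{udr=n\\d\le y,\ r\in I}}\mu(d).
\]
If $R=X^\eta$ and $1\le u,|a|\le X^\delta$, then
\[
\sum_{\substack{q\le X^{\theta-\eps}\\(q,a)=1}}|\Delta_R(f;q,a)|\ll X^{1-\delta}.
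\]
\end{Lemma}
\begin{proof}
Take $\eta\le\eps/4$ as in Proposition \ref{allconv}, and put $j=\lceil1/\eta\rceil$ and $L=X^{\eta/(8j)}$. We may suppose that $y\in\mathbb Z+\frac12$. Let $\mu_0$ be the restriction of $\mu$ to $[1,X^{1/j}]$. On $[1,X]$ we have the identity of Heath-Brown \cite{HB82}, in the form
\[
\mu=\sum_{i=1}^j(-1)^{i-1}\binom ji\mu_0^{*i}*1^{*(i-1)}.
\]
After inserting this we have at most $2j$ variables besides $u$, coupled only by the conditions $d\le y$ and $udr\le Y$.

Split each variable at the powers of $1+1/L$. This gives $\lessapprox L^{2j}=X^{\eta/4}$ boxes. A box whose upper corner satisfies both conditions contributes $\lessapprox X^{1-\eta/2}$, by Proposition \ref{allconv}. Every remaining tuple has $y(1-2j/L)<d\le y$ or $Y(1-2j/L)<udr\le Y$. There are $\lessapprox X/L$ such tuples, so by \eqref{trivial} they contribute $\lessapprox XL^{-1/2}$. Thus $\delta=\eta/(17j)$ suffices.
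\end{proof}

Theorem \ref{reduction} now follows. On $[1,X]$ we have
\[
\Lambda=\mu*\log=\int_1^X\mu*1_{[t,\infty)}\,\frac{dt}t.
\]
So, after decreasing $\delta$, the conclusion of Lemma \ref{mobius} holds for $f=\Lambda1_{[1,Y]}$. It remains to bound
\[
\sum_{q\le X}\frac1{\varphi(q)}\sum_{\substack{\chi\,(q)\\\cond\chi\le R}}|\psi(Y,\chi)-1_{\chi=\chi_0}Y|,
\]
where $R\le X^{1/8}$. This is $O_A(X(\log X)^{-A})$, by the prime number theorem and the standard proof of the Bombieri--Vinogradov theorem \cite[Chapter 28]{Da00}. On GRH it is $\lessapprox R^2X^{1/2}$. Note that these estimates are uniform for $Y\le X$.\qed

\section{Proof of applications}

\begin{proof}[Proof of Proposition \ref{corr}]
We allow $\delta$ to decrease from line to line. For $v\le X^2$ and $y\le X^{\theta-\eps}$, let
\[
\sigma_{v,y}(d)=\frac{d\mu(d)}{\varphi(d)}1_{(d,v)=1}1_{d\le y}.
\]
We claim that, for $\sigma=\sigma_{v,y}$, $Y\le X$ and $1\le|b|\le X^\delta$,
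\begin{equation}\label{sigma}
\sum_{\substack{q\le X^{\theta-\eps}\\(q,b)=1}}\Big|\sum_{\substack{n\le Y\\n\equiv b\,(q)}}(\sigma*1)(n)-\frac Yq\sum_{(d,q)=1}\frac{\sigma(d)}d\Big|\ll X^{1-\delta}.
\end{equation}
Indeed, $\sigma=(h_v*\mu)1_{[1,y]}$, where $h_v$ is multiplicative, with $h_v(p^j)=1$ for $p\mid v$ and $h_v(p^j)=-1/(p-1)$ otherwise. Hence
\[
(\sigma*1)(n)=\sum_uh_v(u)\sum_{\substack{udr=n\\d\le y/u}}\mu(d),\qquad\sum_u\frac{|h_v(u)|}{u^{1/2}}\lessapprox1.
\]
Use Lemma \ref{mobius} for $u\le X^{\delta/2}$, and \eqref{trivial} for the sum of the other terms. This gives a power saving for $\sum_q|\Delta_R|$. By \eqref{charsum}, the characters of conductor at most $R$ supply the main term in \eqref{sigma}, with a total error $\lessapprox R^3y\le X^{1-\eps/4}$. This proves the claim.

Now expand
\[
\sum_{n\le Y}\lambda_z(n)\lambda_w(n+a)=\sum_{d_2\le w}\rho_{w,d_2}\sum_{\substack{n\le Y\\n\equiv-a\,(d_2)}}\lambda_z(n).
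\]
The weights $\rho$ are $\lessapprox1$ and are supported on squarefree numbers. Fix $g=(d_2,a)$, and write $d_2=gq$ and $n=gn'$. Then $(q,a)=1$, $n'\equiv-a/g\pmod q$, and
\[
\lambda_z(gn')=\sum_{g_1\mid g}\sum_{\substack{d\mid n'\\(d,g)=1}}\rho_{z,g_1d}
=\sum_{g_1\mid g}\frac{g_1\mu(g_1)}{\varphi(g_1)}\sum_{\substack{t\le z/g_1\\(t,g_1)=1}}\frac{\mu^2(t)}{\varphi(t)}(\sigma_{gt,\,z/(g_1t)}*1)(n').
\]
Applying \eqref{sigma} with $Y/g$ in place of $Y$, and putting $d_1=g_1d$, we obtain
\[
\sum_{n\le Y}\lambda_z(n)\lambda_w(n+a)=Y\sum_{(d_1,d_2)\mid a}\frac{\rho_{z,d_1}\rho_{w,d_2}}{[d_1,d_2]}+O(X^{1-\delta}).
\]
The sum on the right is the mean of the periodic function $\lambda_z(n)\lambda_w(n+a)$. By \eqref{lambda} and the orthogonality of Ramanujan sums, it equals $\mathfrak S_{\min(z,w)}(a)$.

On GRH, Theorem \ref{reduction} (with its uniformity in $Y$) gives
\[
\sum_{n\le Y}\Lambda(n)\lambda_z(n+a)=Y\sum_{(d,a)=1}\frac{\rho_{z,d}}{\varphi(d)}+O(X^{1-\delta}),
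\]
since the moduli with $(d,a)>1$ contribute $\lessapprox z$. The sum on the right is the mean of $\lambda_z(n+a)$ over the reduced classes $n$ modulo a period. The corresponding mean of $c_q(n+a)$ is $\mu(q)c_q(a)/\varphi(q)$, so this sum equals $\mathfrak S_z(a)$.
\end{proof}

For the two lower bounds we use the positivity argument of \cite{GGOS00,GY01}. Assume GRH, let $\eps$ be small, and put
\[
z=X^{\theta-2\eps},\qquad w=X^\eps,\qquad G=\lambda_z-\lambda_w,\qquad\mathcal L=\log(z/w)=(\theta-3\eps)\log X.
\]
Subtracting $\lambda_w$ removes the singular series. Indeed, by Proposition \ref{corr} and \eqref{sing}, there is a $\delta\in(0,\eps/2]$ such that
\begin{equation}\label{offdiag}
\sum_{n\le Y}f(n)G(n+a)\ll X^{1-\delta}\qquad(f\in\{\Lambda,G\},\ Y\le X,\ 1\le|a|\le X^\delta).
\end{equation}
On the diagonal we have
\begin{equation}\label{diag}
\sum_{n\le Y}f(n)G(n)=Y\mathcal L+O(X)\qquad(f\in\{\Lambda,G\},\ Y\le X).
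\end{equation}
For $f=\Lambda$, this holds because $\lambda_z(p)=\lambda_z(1)=\log z+O(1)$ for primes $p>z$. For $f=G$, we use \cite[Proposition 1.3]{Wa21}, which is proved by a method of Hooley. It states that, on RH,
\[
\sum_{n\le Y}\lambda_z(n)^2=Y\lambda_z(1)+O_\xi(Y^{1/2+\xi}z^{1/2})\qquad(Y\ge z,\ \xi>0).
\]
The case $Y<z$ of \eqref{diag} is trivial. The sums of $\lambda_z\lambda_w$ and $\lambda_w^2$ both equal $Y\lambda_w(1)$ up to an error $\lessapprox zw$, as one sees by expanding the divisor sums. In the same way, $\sum_{n\le Y}G(n)\lessapprox z$.

\begin{proof}[Proof of Theorem \ref{formfactor}]
Let $x=T^\alpha$ with $1\le\alpha\le1+\delta/4$. Put $\omega(u)=\min(u,1/u)$, and
\[
Z(t)=2\sum_\gamma\frac{x^{i\gamma}}{1+(t-\gamma)^2},\qquad A(t)=\sum_n\frac{\Lambda(n)\omega(n/x)}{n^{1/2+it}}.
\]
Montgomery \cite{Mo73} showed that $\int_0^T|Z(t)|^2\,dt=F_T(\alpha)T\log T+O(\log^3T)$. His explicit formula (the Lemma of \cite{Mo73}, with $\sigma=\frac32$) gives $Z(t)=-x^{it}A(t)+O(1)$ when $t\asymp T$ and $T\le x\le T^2$.

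Fix a smooth function $\Psi$, compactly supported in $(0,1)$, with $0\le\Psi\le1$ and $\int\Psi\ge1-\eps$. Since $\int_0^\infty\omega^2\,du/u=1$, we may also fix a smooth real function $W$, compactly supported in $(0,C)$ for some $C\ge1$, with $\int_0^\infty(2\omega W-W^2)\,du/u\ge1-\eps$. Take $X=2Cx$ above, and let
\[
B(t)=\sum_m\frac{G(m)W(m/x)}{m^{1/2+it}}.
\]
Then
\[
\int\Psi\Big(\frac tT\Big)A(t)\overline{B(t)}\,dt=T\sum_{m,n}\frac{\Lambda(n)G(m)\omega(n/x)W(m/x)}{\sqrt{mn}}\widehat\Psi\Big(\frac T{2\pi}\log\frac nm\Big).
\]
Write $m=n+a$. As $x/T\le x^{\delta/4}$, the terms with $|a|>x^{\delta/2}$ are negligible. For any other $a$, the weight multiplying $\Lambda(n)G(n+a)$ is supported on $n\asymp x$, with $n\le X$, and has total variation $O(1/x)$. Partial summation with \eqref{offdiag} and \eqref{diag} shows that the integral equals
\[
T\mathcal L\,\widehat\Psi(0)\int_0^\infty\omega W\,\frac{du}u+O(T).
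\]
The same calculation evaluates $\int\Psi(t/T)|B(t)|^2\,dt$, with $W^2$ in place of $\omega W$. Since $|A|^2\ge2\Re A\overline B-|B|^2$, we conclude that
\[
\int\Psi\Big(\frac tT\Big)|A(t)|^2\,dt\ge(1-\eps)^2T\mathcal L-O(T).
\]
By the triangle inequality in $L^2$, it follows that $F_T(\alpha)\ge(1-\eps)^2(\theta-3\eps)-o(1)$. Relabelling $\eps$ and $\delta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variance}]
Define $G$ and $\mathcal L$ with $3X$ in place of $X$, and write $f_h(x)=\sum_{x<n\le x+h}f(n)$. For $f\in\{\Lambda,G\}$ and $1\le h\le X^\delta$, estimates \eqref{offdiag} and \eqref{diag} give
\[
\int_X^{2X}f_hG_h\,dx=\sum_{|a|<h}(h-|a|)\sum_{X<n\le2X}f(n)G(n+a)+O(h^3X^\eps)=hX\mathcal L+O(hX).
\]
Also $h\int_X^{2X}G_h\,dx\lessapprox h^2z$, so this quantity is $O(hX)$. Expanding the inequality $\int_X^{2X}(\Lambda_h-h-G_h)^2\,dx\ge0$, we obtain
\[
\int_X^{2X}(\Lambda_h-h)^2\,dx\ge hX\mathcal L-O(hX),
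\]
and the theorem follows on relabelling $\eps$.
\end{proof}

\section{Comparison with the alternative hypothesis}
The Alternative Hypothesis, under which the normalised gaps between zeros are half-integers, predicts that $F_T(\alpha)\to2-\alpha$ for $1<\alpha<2$. Montgomery's conjecture predicts the limit $1$. The two agree as $\alpha\downarrow1$, so under either of them the constant in Theorem \ref{formfactor} is best possible when $\theta=1$.

Walker \cite[Section 5]{Wa21} reached the same constant, and indeed the bound $3-2\alpha$, from two hypotheses of square-root strength. One concerns primes in progressions and the other concerns correlations of $\lambda_z$. Beyond GRH we need only one hypothesis, with an arbitrarily small power saving and no reference to primes. The price is that we have no control over $\delta$ in terms of $\eps$, and so we do not obtain $2-\alpha$ on any fixed interval.

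The method has two further limitations, both visible in \eqref{idea}. First, the right-hand side must not depend on $q$. We therefore cannot take a maximum over $a$ inside \eqref{EH}, and the usual applications to bounded gaps between primes are not covered. Second, the exchange lemma can only copy an unweighted variable that is already present. A decomposition of $\Lambda(n)\Lambda(n+a)$ contains terms with no long unweighted variable on either side, and it is these terms that would have to be understood in order to rule out the Alternative Hypothesis by this route.

\end{document}
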